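\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\W}{\mathbf W}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{\textbf{Isolated singularities of the critical\\ fractional $p$-Laplace equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
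We study nonnegative weak solutions of $(-\Delta)^s_pu=u^{p_s^*-1}$ in a punctured ball of $\R^n$, $n\ge2$. For all $0<s<1$ and $1<p<n/s$, we prove that either the singularity is removable, or $u$ is comparable to $|x|^{-(n-sp)/p}$ and asymptotically radial. When $p<2/(1-s)$, and in particular when $1<p\le2$, we also prove that every singular solution in $\R^n\setminus\{0\}$ is radially symmetric and nonincreasing. No energy bound, blow-up rate or decay rate is assumed. This extends theorems of Caffarelli--Gidas--Spruck and Caffarelli--Jin--Sire--Xiong to an operator for which neither a Kelvin transform nor an extension method is available. The proofs combine a one-sided Pohozaev inequality, obtained by continuous Steiner symmetrization, with a principle of positive mass type.

\medskip
\noindent\textit{Keywords:} fractional $p$-Laplacian; isolated singularities; critical exponent; asymptotic symmetry; continuous Steiner symmetrization.

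\medskip
\noindent\textit{MSC (2020):} Primary 35R11, 35B40; Secondary 35B06, 35B33, 35J92.
\end{abstract}

\section{Introduction}

Throughout the paper $n\ge2$, $0<s<1$, $1<p<n/s$, and
\[
(-\Delta)^s_pu(x):=\operatorname{P.V.}\int_{\R^n}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{n+sp}}\,dy .
\]
Put $p_s^*:=\frac{np}{n-sp}$, $q:=p_s^*-1$ and $\alpha:=\frac{n-sp}{p}$. Extremals of the fractional Sobolev inequality solve $(-\Delta)^s_pu=u^q$ after normalization \cite{BMS}. We consider this equation near an isolated singularity:
\begin{equation}\label{eq}
(-\Delta)^s_pu=u^{q}\quad\text{in }B_1\setminus\{0\},\qquad u\ge0\quad\text{in }\R^n .
\end{equation}
The equation is invariant under $u\mapsto\varrho^\alpha u(z+\varrho\,\cdot)$, and a positive multiple of $|x|^{-\alpha}$ is a solution \cite{FS}. The basic question is whether every singular solution shares the blow-up rate and, asymptotically, the symmetry of this example.

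For the Laplacian, the answer is the theorem of Caffarelli, Gidas and Spruck \cite{CGS}, later refined in \cite{KMPS}. Caffarelli, Jin, Sire and Xiong \cite{CJSX} proved its analogue for the fractional Laplacian; see \cite{YZ} for subcritical powers. These works on the critical equation rely on the Kelvin transform. For the local $p$-Laplacian the theory is very recent. Zhang \cite{Zh} classified the positive entire solutions, and Yang \cite{Ya} classified isolated singularities and proved the symmetry of global singular solutions. Xu and Yang \cite{XY2,XY3} treated the Serrin exponent and the range between the Serrin and Sobolev exponents.

For the fractional $p$-Laplacian with $p\ne2$, Chen and Li \cite{CL} developed the moving plane method for $C^{1,1}$ solutions. Biswas--Roy--Sen \cite{BRS}, Ye--Zhang \cite{YeZ} and Xu--Yang \cite{XY} lowered the required regularity. In particular, \cite{XY} shows for $1<p\le2$ that entire solutions of the critical equation are radial if they have finite energy, or if $|x|^\alpha u$ is suitably small at infinity. Both conditions already fail for the model singular solution. Kim and Lee \cite{KL} developed a nonlocal counterpart of Serrin's theory of singularities, modelled on $(-\Delta)^s_pu=0$. To our knowledge, neither the upper bound $u\le C|x|^{-\alpha}$ nor any symmetry property was known for \eqref{eq} with $p\ne2$.

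The purpose of this paper is to answer the question in the full range of $s$ and $p$. Let $L^{p-1}_{sp}(\R^n)$ be the space of functions $v$ with $\int|v|^{p-1}(1+|x|)^{-n-sp}dx<\infty$. A \emph{solution} in an open set $D$ is a function $0\le u\in W^{s,p}_{\rm loc}(D)\cap C(D)\cap L^{p-1}_{sp}(\R^n)$ that satisfies the equation weakly in $D$. Our first ingredient says that a concentrated bump cannot be surrounded by a long annulus on which $u$ is small.

\begin{theorem}[Neck principle]\label{thm:neck}
There is $\eta_0=\eta_0(n,s,p)>0$, and for every $\kappa>0$ there is $\Lambda=\Lambda(n,s,p,\kappa)$, with the following property. For each solution $u$ of \eqref{eq} there is $R_*>0$ such that, if $B_{\Lambda\varrho}(z)\Subset B_{R_*}\setminus\{0\}$ and $u\ge\kappa\varrho^{-\alpha}$ in $B_\varrho(z)$, then
\[
\max_{\varrho\le|x-z|\le\Lambda\varrho}|x-z|^\alpha u(x)>\eta_0 .
\]
\end{theorem}

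Our main result is the following. We write $\bar u(r)$ for the mean of $u$ over $\partial B_r$.

\begin{theorem}\label{thm:local}
Let $n\ge2$, $0<s<1$ and $1<p<n/s$, and let $u$ be a solution of \eqref{eq}. Then either $u$ extends to a solution in $B_1$, or
\begin{equation}\label{eq:rate}
0<\liminf_{x\to0}|x|^{\frac{n-sp}p}u(x)\le\limsup_{x\to0}|x|^{\frac{n-sp}p}u(x)\le C(n,s,p)
\end{equation}
and
\begin{equation}\label{eq:sym}
u(x)=\bar u(|x|)\,(1+o(1))\qquad\text{as }x\to0 .
\end{equation}
\end{theorem}

In the punctured space the symmetry is exact.

\begin{theorem}\label{thm:global}
Assume in addition that $p<\frac2{1-s}$. Let $u$ be a solution of $(-\Delta)^s_pu=u^q$ in $\R^n\setminus\{0\}$ whose singularity is not removable. Then $u$ is radially symmetric and radially nonincreasing about the origin.
\end{theorem}

\begin{remark}
The extra condition in Theorem~\ref{thm:global} holds whenever $p\le2$. It is used only to apply the Lipschitz estimate of \cite{BS}, and we do not know whether it is needed. We do not classify the radial singular solutions, and we obtain no rate in \eqref{eq:sym}.
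\end{remark}

The proofs do not use moving planes. We slice the superlevel sets of a function by parallel lines and lengthen each resulting interval about its midpoint. This is a continuous Steiner symmetrization followed by a dilation. It increases the function, and its first variation can therefore be estimated without differentiating the solution. The outcome is a Pohozaev inequality with an additional nonnegative term that vanishes only for radial functions. We apply it to the potential of a piece of the measure $u^q\,dx$. This gives both Theorem~\ref{thm:neck} and a bound for the number of scales at which $u$ concentrates at more than one point.

Continuous Steiner symmetrization was developed as a tool for symmetry problems by Brock \cite{Br}. It was applied to nonlocal energies in \cite{CHVY,DV}. A version that fixes high superlevel sets was used for the local subcritical equation in \cite{XY3}, and Section~\ref{sec:global} uses the same device. The idea of localizing a virial identity by means of the intervals of superlevel sets along lines comes from the recent proofs of the Lane--Emden conjectures \cite{OAI,MW}. Theorem~\ref{thm:neck} is modelled on Schoen's analysis of isolated simple blow-up points, as presented in \cite{Li}, and on its $p$-Laplace versions \cite{QZ,Zh}. Our selection of minimal scales is a form of the doubling argument of \cite{PQS}.

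Section~\ref{sec:pre} collects potential estimates and comparison results. The Pohozaev inequality is derived in Section~\ref{sec:sym}. Theorems~\ref{thm:neck}, \ref{thm:local} and \ref{thm:global} are proved in Sections~\ref{sec:neck}, \ref{sec:local} and \ref{sec:global}.

\section{Preliminaries}\label{sec:pre}

We write $\cL=(-\Delta)^s_p$, $G(t)=|t|^{p-2}t$, $K=K(x,y)=|x-y|^{-n-sp}$ and $v_{xy}=v(x)-v(y)$. Thus
\[
\langle\cL v,\varphi\rangle=\frac12\iint G(v_{xy})\varphi_{xy}K,\qquad \cE(v):=\frac1{2p}\iint|v_{xy}|^pK .
\]
Let $\beta:=\frac{n-sp}{p-1}$. We have $\alpha(q+1)=n$, $\alpha q=sp+\alpha(p-1)$, $\beta>\alpha$ and $q\beta>n$. Fix $\gamma$ with $s<\gamma<\min\{1,\frac{sp}{p-1}\}$, and set
\[
T(v;x,r):=\Big(r^{sp}\!\int_{\R^n}\frac{|v(y)|^{p-1}\,dy}{(r+|y-x|)^{n+sp}}\Big)^{\frac1{p-1}},\qquad
\W^\mu(x,r):=\int_0^r\Big(\frac{\mu(B_t(x))}{t^{n-sp}}\Big)^{\frac1{p-1}}\frac{dt}t .
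\]
In Sections~\ref{sec:pre} and~\ref{sec:sym}, the constants $c,C$ depend only on $n,s,p$. We use the comparison principle in the following form: if $\varphi=(\psi-w)^+$ is a compactly supported test function and $\langle\cL\psi-\cL w,\varphi\rangle\le0$, then $\varphi=0$.

\begin{lemma}\label{lem:known}
Let $0\le v\in L^{p-1}_{sp}(\R^n)$ be bounded and of class $W^{s,p}_{\rm loc}$ in $B_{16r}(x)$, and let $\cL v=\mu\ge0$ there. The lower semicontinuous representative of $v$ satisfies
\begin{gather}
T(v;x,r)\le C\inf_{B_r(x)}v,\label{eq:wh}\\
c\,\W^\mu(x,r)\le v(x)\le C\,\W^\mu(x,4r)+C\,T(v;x,r).\label{eq:wolff}
\end{gather}
If $\mu\le M\,dx$ in $B_{2r}(x)$, then
\begin{equation}\label{eq:holder}
r^\gamma[v]_{C^\gamma(B_r(x))}\le C\Big(\sup_{B_{2r}(x)}v+T(v;x,r)+(r^{sp}M)^{\frac1{p-1}}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The Wolff estimates \eqref{eq:wolff} are proved in \cite{KMS} for $p>2-s/n$ and in \cite{KLL,KLL2} for all $p>1$. Estimate \eqref{eq:holder} is proved in \cite{BLS} for $p\ge2$ and in \cite{GL} for $p<2$.

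For \eqref{eq:wh}, take $x=0$ and $r=1$. The contribution of $B_3$ to $T$ is controlled by the weak Harnack inequality \cite[Theorem~1.2]{DKP}. Let $\cL\phi=1$ in $B_2$ and $\phi=0$ outside $B_2$. For $a,b\ge0$ we have $G(a)-G(a-b)\ge cb^{p-1}-Ca^{p-1}$. Hence $\delta\phi+v\one_{B_3^c}$ is a subsolution in $B_2$ when $\delta^{p-1}$ is a small multiple of $\int_{B_3^c}v^{p-1}|y|^{-n-sp}dy$. By comparison, $v\ge c\delta$ in $B_1$.
\end{proof}

We record three identities. If $\omega(x,y)$ is symmetric and $P$ is a function of one variable, then
\begin{equation}\label{eq:comm}
\frac12\iint\omega\,G(v_{xy})\varphi_{xy}K=\frac12\iint G(v_{xy})(P\varphi)_{xy}K+\iint(\omega(x,y)-P(x))G(v_{xy})\varphi(x)K ,
\end{equation}
where the integrals may be taken over any product $\Omega\times\Omega$ on which they converge absolutely. Let $\Phi$ be nondecreasing with $(\Phi')^{p-1}$ bounded and Lipschitz. Taking $\omega=(\Phi(v)_{xy}/v_{xy})^{p-1}$ and $P=\Phi'(v)^{p-1}$ gives
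\begin{equation}\label{eq:chain}
\cL\Phi(v)=P\,\cL v+\int(\omega(x,y)-P(x))G(v_{xy})K\,dy .
\end{equation}
By the mean value theorem, $|\omega-P(x)|\le\operatorname{Lip}((\Phi')^{p-1})|v_{xy}|$. Since $\gamma>s$, the last integral converges wherever $v\in C^\gamma$.

Finally, let $\Omega$ be a ball, an annulus or the exterior of a ball. Let $\varphi\in C^\gamma(\overline\Omega)$ have bounded support, and suppose that near this support $v\in C^\gamma$ and $\cL v=g$ in $\Omega$. Then
\begin{equation}\label{eq:green}
\int_\Omega g\varphi=\frac12\iint_{\Omega\times\Omega}G(v_{xy})\varphi_{xy}K+\int_\Omega\int_{\Omega^c}G(v_{xy})\varphi(x)K\,dy\,dx .
\end{equation}
To see this, test with $\zeta_j\varphi$, where $\zeta_j\uparrow\one_\Omega$ and $\nabla\zeta_j$ is bounded in $L^1$. The region $|x-y|<\eps$ contributes $O(\eps^{(\gamma-s)p}+\eps^{\gamma(p-1)+1-sp})$ uniformly in $j$, and both exponents are positive.

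We treat two cases at the same time:
\begin{itemize}
\item[(L)] $u\not\equiv0$ solves \eqref{eq}. We put $B^*=B_{1/2}$, and $R_*\in(0,10^{-3})$ will be fixed below.
\item[(G)] $u$ is a solution in $\R^n\setminus\{0\}$ that is unbounded near $0$. We put $B^*=\R^n$ and $R_*=\infty$.
\end{itemize}
The functions $w$ that we compare with barriers may be unbounded near the origin. If $w$ is bounded on a set $D$, then ``$\cL w\ge g$ on $D$'' means that $\langle\cL\min\{w,M\},\varphi\rangle\ge\int g\varphi$ for all large $M$ and all bounded, nonnegative, compactly supported test functions $\varphi$ that vanish outside $D$. This suffices for comparison with bounded barriers.

\begin{lemma}\label{lem:basic}
If $u$ is bounded near $0$, the singularity is removable. In general, for every ball $B_r(x)\subset B_{4R_*}$,
\begin{equation}\label{eq:mass}
T(u;x,r)\le C\inf_{B_r(x)}u\le Cr^{-\alpha},\qquad\int_{B_r(x)}u^q\le Cr^\alpha ,
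\end{equation}
and \eqref{eq:wolff} holds for $u$ at $x\ne0$ with $\mu=u^qdx$. If $0\notin B_{2r}(x)$ and $u\le Mr^{-\alpha}$ in $B_{2r}(x)$, then
\begin{equation}\label{eq:harnack}
\sup_{B_r(x)}u\le C(M)\,T(u;x,r).
\end{equation}
If $0\le w\le u$ and the truncations of $w$ are in $W^{s,p}_{\rm loc}$, then on every subset of $\{w=u\}$ where $u$ is bounded,
\begin{equation}\label{eq:trunc}
\cL w\ge u^q+\int\big[G(u(x)-w(y))-G(u(x)-u(y))\big]K\,dy .
\end{equation}
\end{lemma}

\begin{proof}
Let $u_M=\min\{u,M\}$. Test the equation with $\varphi\,\theta(u)$, where $\theta$ is a nonincreasing Lipschitz approximation of $\one_{(-\infty,M)}$. This gives $\mu_M:=\cL u_M\ge u^q\one_{\{u<M\}}$ away from $0$. Since $sp<n$, there are cutoff functions that vanish near $0$, tend to $1$, and have seminorms tending to $0$. Testing with $(M-u_M)\zeta^p$ therefore shows that $u_M\in W^{s,p}_{\rm loc}$ across $0$, and the inequality extends across $0$. If $u$ is bounded near $0$, the equation itself extends, and \eqref{eq:holder} gives continuity.

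Lemma~\ref{lem:known} for $u_M$ yields the first inequality in \eqref{eq:mass}, and also
\[
\mu_M(B_r(x))\le Cr^{n-sp}\big(\inf_{B_r(x)}u\big)^{p-1}.
\]
Letting $M\to\infty$ and using $q>p-1$, we obtain the rest of \eqref{eq:mass}. Moreover, $\mu_M(B_r)\le Cr^\alpha$, and $\mu_M\to u^q$ locally uniformly away from $0$. So \eqref{eq:wolff} passes to the limit.

For $r\le r_1<r_2\le2r$, apply \eqref{eq:wolff} with radius $c(M)(r_2-r_1)$ and use $u^q\le M^{q-p+1}r^{-sp}u^{p-1}$. This gives
\[
\sup_{B_{r_1}(x)}u\le\frac12\sup_{B_{r_2}(x)}u+C(M)\Big(\frac r{r_2-r_1}\Big)^{\frac n{p-1}}T(u;x,r),
\]
and the usual iteration gives \eqref{eq:harnack}. To prove \eqref{eq:trunc}, subtract the weak forms of $\cL\min\{w,M\}$ and $\cL u_{M'}$, where $M'\ge M$, and let $M'\to\infty$.
\end{proof}

In particular $u>0$ in the punctured domain, and in case (L) we have $c_0:=\inf_{B_{3/4}}u>0$.

For $0\le g\in L^1\cap L^\infty(\R^n)$, let $\cP g$ be the minimizer of $\cE(v)-\int gv$ among functions $v\in L^{p_s^*}(\R^n)$ with $\cE(v)<\infty$. Then $\cL\cP g=g$, and $\cP$ preserves order. By Lemma~\ref{lem:known}, $\cP g$ is continuous, vanishes at infinity, and is comparable to $\W^g(\cdot,\infty)$.

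\begin{lemma}\label{lem:dom}
Put $\eps_1=0$ in case {\rm(G)}, and let $\eps_1>0$ be a sufficiently small multiple of $c_0$ in case {\rm(L)}. Let $V=\cP g$ and $w\ge0$, and suppose that $\cL w\ge g$ on $B^*\cap\{w<V+\eps_1\}$. In case {\rm(L)} suppose also that $w\ge c_0$ in $B_{3/4}$ and $V\le\eps_1$ outside $B_{1/4}$. Then
\[
w\ge V+\eps_1\quad\text{in }B^*,\qquad w\ge V-\eps_1\quad\text{in }\R^n .
\]
\end{lemma}

\begin{proof}
In case (G), compare $w$ with $V-\eps$ and let $\eps\to0$. In case (L), let $\psi$ equal $V+\eps_1$ in $B_{1/2}$, $c_0$ in $B_{3/4}\setminus B_{1/2}$, and $0$ elsewhere. Then $\psi\le w$ outside $B_{1/4}$. For $x\in B_{1/4}$ and $a=V(x)$,
\[
\cL\psi(x)-g(x)\le C\eps_1(a+\eps_1)^{p-2}-c\,c_0(a+c_0)^{p-2}\le0 .
\]
Hence $\psi\le w$.
\end{proof}

All potentials used below are bounded outside $B_{1/4}$ by $C(n,s,p)R_*^{\beta-\alpha}$. In case (L) we fix $R_*$ so that this is at most $\eps_1$.

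\begin{lemma}\label{lem:decay}
There is $\eta_0=\eta_0(n,s,p)>0$ with the following property. Let $B_R(z)\subset B_{R_*}$, with $z=0$ or $0\notin B_R(z)$, and let $0\le\varrho<R$. If $u\le\eta_0|x-z|^{-\alpha}$ for $\varrho<|x-z|<R$, then in the same region
\[
u\le C\big(\varrho^{\beta-\alpha}|x-z|^{-\beta}+R^{-\alpha}\big).
\]
\end{lemma}

\begin{proof}
It suffices to treat $\varrho>0$, so let $z=0$ and $\varrho=1$. Put $A=B_R\setminus\overline B_1$. By \eqref{eq:wolff} and \eqref{eq:mass},
\begin{equation}\label{eq:dec1}
u(x)\le C(|x|^{-\beta}+R^{-\alpha})+C\,\W^{u^q\one_A}(x,R),\qquad x\in A ;
\end{equation}
for $|x|\le2$ or $|x|\ge R/2$ this follows directly from the hypothesis. Fix $\theta_1\in(n/q,\beta)$ and $0<\theta_2<\min\{\beta,sp/q\}$. Let $\phi=|x|^{-\theta_1}+R^{\theta_2-\alpha}|x|^{-\theta_2}$ and $m=\sup_Au/\phi$.

For $0<\theta<\beta$, the Wolff potential of $|x|^{-sp-\theta(p-1)}$ is a multiple of $|x|^{-\theta}$. Since $u^q\le\eta_0^{q-p+1}|x|^{-sp}(m\phi)^{p-1}$ in $A$, \eqref{eq:dec1} gives $m\le C+m/2$ for small $\eta_0$. Thus $u^q\le C\phi^q$ in $A$. Because $q\theta_1>n$ and $q\theta_2<sp$, the last term in \eqref{eq:dec1} is then at most $C(|x|^{-\beta}+R^{-\alpha})$.
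\end{proof}

\section{A one-sided Pohozaev inequality}\label{sec:sym}

Fix $e\in\mathbb S^{n-1}$ and write $x=(x',x_e)$ with $x'\in e^\perp$. Let $\sigma:\R\to\R$ be nondecreasing and Lipschitz. Given a finite union $F\subset\R$ of disjoint compact intervals, translate each interval so that its midpoint obeys $\dot c=-\sigma(c)$, and merge intervals when they meet. Call the resulting set at time $\tau$ $S_\tau F$. The distance between two midpoints cannot increase, so $S_\tau$ preserves inclusions. It also preserves measure. For a bounded open set $E$, let $S_\tau E$ be the union of the interiors of the sets $S_\tau F$ with $F\subset E$.

Let $V\ge0$ be continuous and vanish at infinity. Applying $S_\tau$ to all slices
\[
E(t,x'):=\{x_e:V(x',x_e)>t\}
\]
gives the superlevel sets of a lower semicontinuous function $S_\tau V$, equimeasurable with $V$.

Call $(t,x')$ \emph{regular} if $t$ is not a local minimum value of $V(x',\cdot)$. For each $x'$ this excludes only countably many $t$. For a regular slice $E$, the components have disjoint closures, and points with $V<t$ accumulate at each endpoint. We will use the following fact.
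\begin{itemize}
\item[($*$)] Let $I$ be a component of a regular slice $E$ and let $\eta>0$. There are a compact interval $I'\subset I$ and $\tau_0>0$ such that, whenever $I'\subset F\subset E$ and $\tau\le\tau_0$, the interval of $S_\tau F$ into which $I'$ has moved has its endpoints within $\eta$ of those of $I$.
\end{itemize}
Indeed, the speeds are bounded. So the intervals that have merged with $I'$ by time $\tau$ were separated by gaps of total length $O(\tau)$, whereas $E^c$ has positive measure near each endpoint of $I$.

For subsets of the lines over $x'\ne y'$, put $Q(E,E')=\int_E\int_{E'}K\,dy_e\,dx_e$. For bounded intervals $I,J$ with midpoints $c_I,c_J$ we have $Q(I,J)=\phi(c_I-c_J)$. Here $\phi$ depends on $|I|$, $|J|$ and $|x'-y'|$; it is even and $C^1$, and $\phi'<0$ on $(0,\infty)$. Therefore
\[
a(I,J):=-\big(\sigma(c_I)-\sigma(c_J)\big)\phi'(c_I-c_J)
\]
is positive unless $\sigma(c_I)=\sigma(c_J)$, and it depends continuously on the endpoints. Define
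\begin{equation}\label{eq:A}
\cA^\sigma_e(V):=\iint_{0<t'<t}(p-1)(t-t')^{p-2}\iint_{e^\perp\times e^\perp}\sum_{I,J}a(I,J)\,dx'dy'\,dt'dt ,
\end{equation}
where $I$ and $J$ run over the bounded components of $E(t,x')$ and $E(t',y')$. This makes sense for every function that is continuous outside a closed countable set. Let $\cA(V)$ be the mean of $\cA_e^\sigma(V)$ over $e\in\mathbb S^{n-1}$ for the choice $\sigma(c)=c$. It is invariant under $V\mapsto\varrho^\alpha V(z+\varrho\,\cdot)$.

\begin{lemma}\label{lem:flow}
Let $V\ge0$ be continuous and vanish at infinity, with $\cE(V)<\infty$. Then $\cE(S_\tau V)\le\cE(V)$ and
\[
\liminf_{\tau\downarrow0}\frac{\cE(V)-\cE(S_\tau V)}\tau\ge\cA^\sigma_e(V).
\]
The same holds if in both energies $K$ is replaced by $K_\tau:=(\mathrm e^{2\tau}|x_e-y_e|^2+|x'-y'|^2)^{-\frac{n+sp}2}$.
\end{lemma}

\begin{proof}
The layer cake formula gives
\[
\cE(V)=\iint_{0<t'<t}(p-1)(t-t')^{p-2}\int_{\{V>t\}}\int_{\{V\le t'\}}K .
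\]
On a pair of lines, the inner integral equals a constant times $|E|$, minus $Q(E,E')$, where $E=E(t,x')$ and $E'=E(t',y')$. For finite unions $F\subset E$ and $F'\subset E'$, the derivative of $Q(S_\tau F,S_\tau F')$ is the sum of $a(I,J)\ge0$ over the current intervals. Keep finitely many terms, use ($*$), and let $F\uparrow E$ and $F'\uparrow E'$. For regular slices we get
\[
\liminf_{\tau\downarrow0}\tau^{-1}\big[Q(S_\tau E,S_\tau E')-Q(E,E')\big]\ge\sum_{I,J}a(I,J),
\]
and the bracket is nonnegative for all slices. Fatou's lemma finishes the proof. The argument applies to $K_\tau$, which is decreasing in $|x_e-y_e|$ and tends to $K$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Let $U\ge0$ be continuous outside a closed countable set $Z$.
\begin{itemize}
\item[(i)] If $V_k\to U$ locally uniformly outside $Z$, then $\cA^\sigma_e(U)\le\liminf\cA^\sigma_e(V_k)$. This remains true if, for $V_k$, one counts only intervals in $B_{\Lambda_k}$ and levels in $(\Lambda_k^{-1},\Lambda_k)$, where $\Lambda_k\to\infty$.
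\item[(ii)] Suppose that $\int_{B_R}U^q\le CR^\alpha$ for large $R$. Then for a.e.\ $e$, almost every slice has only bounded components. If also $\cA(U)=0$, then $U$ is radially symmetric and nonincreasing about some point.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Almost every line misses $Z$. Each bounded component of a regular slice of $U$ is a limit of components of the corresponding slices of $V_k$. Apply Fatou's lemma.

(ii) Since $\alpha<n$, we have $\int_{\{U>t\}}(1+|x|)^{-n}dx<\infty$ for $t>0$. So almost every ray from a given point leaves $\{U>t\}$, and Fubini's theorem gives the first assertion.

Let $\cA(U)=0$ and $U\not\equiv0$. Then for a.e.\ $e$ there is a number $c(e)$ such that almost every nonempty slice is one interval with midpoint $c(e)$. Let $\Psi$ be the convolution of $\min\{U,1\}$ with a Gaussian. For such $e$, we have $\partial_e\Psi(z)=0$ exactly when $z\cdot e=c(e)$. The hyperplanes belonging to $n$ independent such directions meet at a critical point $z_0$ of $\Psi$. Hence $c(e)=z_0\cdot e$ for a.e.\ $e$, which proves the claim.
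\end{proof}

Let $\Gamma$ be closed and let $V(x)>t$. Denote by $\pi_\Gamma(x,t)$ the proportion of directions $e$ for which the component of $x$ in $\{V>t\}\cap(x+\R e)$ has closure meeting $\Gamma$.

\begin{proposition}\label{prop:poho}
Let $V=\cP g$, and suppose that $g\ge\Phi(V)$ in an open set $\Omega$, where $\Phi\ge0$ has finitely many discontinuities. Then
\[
\cA(V)+\int_\Omega\int_0^{V(x)}\Phi(t)\big(1-\pi_{\Omega^c}(x,t)\big)\,dt\,dx\le\frac1{q+1}\int_{\R^n}gV .
\]
\end{proposition}

\begin{proof}
Take $\sigma(c)=c$ and $V^\tau(x',x_e):=S_\tau V(x',\mathrm e^{-\tau}x_e)$. The intervals now keep their midpoints and grow by the factor $\mathrm e^\tau$, merging when they meet. So each slice $E^\tau$ of $V^\tau$ contains the slice $E$ of $V$, and $V^\tau\ge V$.

Each component $H$ of $E^\tau$ satisfies $|H|=\mathrm e^\tau|H\cap E|$. This is clear for finite unions and passes to increasing limits. Let $E=E(t,x')$ be regular, with $\Phi$ continuous at $t$, and let $I$ be a component with $\overline I\subset\Omega$. The component $H\supset I$ satisfies $|H\setminus E|\ge(1-\mathrm e^{-\tau})|I|$. By ($*$), the set $H\setminus E$ shrinks to the endpoints of $I$, where $V=t$. Thus
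\[
\liminf_{\tau\downarrow0}\frac1\tau\int_{E^\tau\setminus E}g\ge\Phi(t)\sum_{\overline I\subset\Omega}|I| .
\]
On the other hand, $\int g(V^\tau-V)\le\cE(V^\tau)-\cE(V)$ by convexity. Also, $\cE(V^\tau)$ is the energy of $S_\tau V$ for the kernel $\mathrm e^{2\tau}K_\tau$. Lemma~\ref{lem:flow} and Fatou's lemma give
\[
\cA^\sigma_e(V)+\int_0^\infty\Phi(t)\int_{e^\perp}\sum_{\overline I\subset\Omega}|I|\,dx'dt\le\frac1{2p}\iint|V_{xy}|^p\Big(2-(n+sp)\frac{|x_e-y_e|^2}{|x-y|^2}\Big)K .
\]
The mean of the right side over $e$ is $\frac{n-sp}n\cE(V)=\frac1{q+1}\int gV$.
\end{proof}

We measure the errors caused by $\partial\Omega$ in terms of
\[
\ell(x):=\sup\{r\le|x|/8:\ u\le r^{-\alpha}\text{ in }B_r(x)\}.
\]
Note that $u\,\ell^\alpha\le1$. Put
\[
\cQ_\Gamma(x):=u(x)\int_\Gamma\big(|u_{xy}|^{p-1}+|V_{xy}|^{p-1}\big)K\,dy+\int_0^{V(x)}t^q\pi_\Gamma(x,t)\,dt .
\]

\begin{lemma}\label{lem:err}
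Let $V=\cP g$, with $g\le2u^q$ and $V\le u$ in $B^*$. Let $0<|x|<R_*$ and $0<d:=\dist(x,\Gamma)\le R_*$. Then
\[
\cQ_\Gamma(x)\le C\,u(x)\,\ell(x)^{\alpha+s-n}d^{-s}.
\]
If $\Gamma=\overline B_\xi$, the right side may be multiplied by $(\xi/|x|)^\nu$, where $\nu=\nu(n,s,p)>0$.
\end{lemma}

\begin{proof}
Write $\ell=\ell(x)$. By \eqref{eq:wh} and \eqref{eq:mass}, both $T(u;x,r)$ and $T(V;x,r)$ are at most $Cr^{-\alpha}$. Use \eqref{eq:holder} for $|y-x|<\ell/4$, noting that $\gamma(p-1)-sp>-s$, and use the bounds on $T$ elsewhere. This gives
\[
\int_{|y-x|>d}\big(|u_{xy}|^{p-1}+|V_{xy}|^{p-1}\big)K\,dy\le C\ell^{-\alpha q}(\ell/d)^s=C\ell^{\alpha+s-n}d^{-s}.
\]
If $\Gamma=\overline B_\xi$ and $|x|>2\xi$, then by \eqref{eq:mass} the integral over $\Gamma$ is at most
\[
C|x|^{-n-sp}\xi^n\big(\ell^{-\alpha(p-1)}+\xi^{-\alpha(p-1)}\big)\le C(\xi/|x|)^{sp+\alpha}\ell^{\alpha+s-n}d^{-s}.
\]
A component that reaches $\Gamma$ contains a segment of length $d$ starting at $x$. Hence
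\[
\pi_\Gamma(x,t)\le2|\{V>t\}\cap B_d(x)|/|B_d|\le C(td^\alpha)^{-q}.
\]
We also have $\pi_\Gamma\le1$, and $\pi_\Gamma\le C\xi/|x|$ if $\Gamma=\overline B_\xi$. Since $s<\alpha q$, interpolation gives $\pi_\Gamma\le C(td^\alpha)^{-s/\alpha}$, with the extra factor $(\xi/|x|)^{1-s/(\alpha q)}$ if $\Gamma=\overline B_\xi$. Integrate in $t$ and use $V\le u\le\ell^{-\alpha}$.
\end{proof}

Let $\Omega\subset B_{R_*}$ be a ball with $0\notin\overline\Omega$, or an annulus $\{\xi<|x|<R\}$. Put $V_\Omega:=\cP(u^q\one_\Omega)$. By Lemma~\ref{lem:dom}, $V_\Omega\le u$ in $B^*$. Define
\[
\cM(\Omega):=\cA(V_\Omega)+\int_\Omega(u-V_\Omega)u^q .
\]

\begin{proposition}\label{prop:M}
We have $\cM(\Omega)\le C\int_\Omega\ell^{s-n}\,\mathfrak d\,dx$. Here $\mathfrak d=\dist(x,\partial\Omega)^{-s}$ for a ball, and $\mathfrak d=(R-|x|)^{-s}+(|x|-\xi)^{-s}(\xi/|x|)^\nu$ for an annulus.
\end{proposition}

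\begin{proof}
Let $V=V_\Omega$ and $h=u-V$. Young's inequality can be written as
\begin{equation}\label{eq:young}
(p-1)G(a)(b-a)\le\big(G(b)-G(a)\big)b,\qquad a,b\in\R .
\end{equation}
Apply \eqref{eq:green} with $(v,\varphi)=(V,h)$, $(u,u)$ and $(V,u)$, and add the results with weights $p-1$, $-1$ and $1$. By \eqref{eq:young} with $a=V_{xy}$ and $b=u_{xy}$, the integral over $\Omega\times\Omega$ is nonpositive. Hence $\int_\Omega hu^q\le C\int_\Omega\cQ_{\Omega^c}$. Proposition~\ref{prop:poho} with $\Phi(t)=t^q$ gives
\[
\cA(V)\le\frac1{q+1}\int_\Omega V(u^q-V^q)+\int_\Omega\cQ_{\Omega^c}.
\]
Since $V(u^q-V^q)\le q\,hu^q$, Lemma~\ref{lem:err} finishes the proof.
\end{proof}

\section{Proof of the neck principle}\label{sec:neck}

Theorem~\ref{thm:neck} is contained in part (a) of the next proposition. Part (b) allows the bump to contain the singular point.

\begin{proposition}\label{prop:neck}
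For every $\kappa>0$ there is $\Lambda=\Lambda(n,s,p,\kappa)$ such that no ball $B_{\Lambda\varrho}(z)\subset B_{R_*}$ satisfies
\[
u\ge\kappa\varrho^{-\alpha}\ \text{ in }B_\varrho(z),\qquad u\le\eta_0|x-z|^{-\alpha}\ \text{ for }\varrho\le|x-z|\le\Lambda\varrho,
\]
together with one of the following conditions:
\begin{itemize}
\item[(a)] $0\notin\overline{B_{\Lambda\varrho}(z)}$;
\item[(b)] we are in case {\rm(L)}, $z=0$, and $\liminf_{\xi\to0}\mathcal H(\xi)=0$, where
\[
\mathcal H(\xi):=\int_{\xi<|x|<\Lambda\varrho}u\,\ell^{\alpha+s-n}(|x|-\xi)^{-s}(\xi/|x|)^\nu\,dx .
\]
\end{itemize}
\end{proposition}

The idea is to write $u=V+h$, where $V$ is the potential of the bump. The remainder $h$ is nearly a positive constant on the bump, and this makes the equation for $V$ strictly subcritical.

\begin{proof}
Suppose that such a ball exists. Normalize $z=0$ and $\varrho=1$, rescaling $B^*$, $c_0$ and $\eps_1$ accordingly. Constants may now depend on $\kappa$. We choose, in this order, a small $\eps>0$, a large integer $J$ and a large $L$, and put $\Lambda=(4L)^{\beta/\alpha}$. In case (a) let $\Omega=\R^n$. In case (b) let $\Omega=\{|x|>\xi\}$, where $\xi\to0$ along a sequence with $\mathcal H(\xi)\to0$. By Lemma~\ref{lem:decay} and \eqref{eq:wolff},
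\begin{equation}\label{eq:ubounds}
u\ge c(1+|x|)^{-\beta}\ \text{ in }B_{4L},\qquad u\le C|x|^{-\beta}\ \text{ for }1\le|x|\le4L .
\end{equation}

\step{Step 1: Truncation far away.}
Let $\lambda=C_1L^{-\beta}$, where $C_1$ is large, so that $u<\lambda$ for $L\le|x|\le4L$. Put $w=u$ in $B_{4L}$ and $w=\min\{u,\lambda\}$ elsewhere. In $B_L$, away from the singular point,
\[
\cL w=u^q+f(x,u(x)),\qquad f(x,a):=\int_{\{|y|>4L,\ u>\lambda\}}\big[G(a-\lambda)-G(a-u(y))\big]K\,dy\ge0 .
\]
Write $f_0=f(0,\cdot)$. The bracket equals $b^{p-1}\phi((a-\lambda)/b)$, where $b=u(y)-\lambda$ and $\phi(\theta)=G(\theta)-G(\theta-1)$. On $[0,\infty)$ the function $\phi$ is continuous and comparable to $(1+\theta)^{p-2}$, and $\theta^{2-p}\phi(\theta)\to p-1$ as $\theta\to\infty$. Moreover,
\[
p\int_0^\theta\phi-\theta\phi(\theta)=1+G(\theta-1)\ge0 .
\]
Consequently, the following hold for $a,a'\ge2\lambda$ and $|x|\le L$.
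\begin{itemize}
\item[(f1)] $f(x,a')$ is comparable to $f_0(a)$ when $a'$ is comparable to $a$. There is $\delta_0=\delta_0(\eps)>0$ such that $|f(x,a')-f_0(a)|\le\eps f_0(a)$ if $|a'/a-1|\le\delta_0$ and $|x|\le\delta_0L$.
\item[(f2)] $(a-\lambda)f_0(a)\le p\int_\lambda^af_0\le Caf_0(a)$.
\item[(f3)] $f(x,a)\le CL^{-n}(a/\lambda)^{(p-2)^+}$.
\end{itemize}
For (f3) we used $T(u;0,L)\le C\lambda$. Since $n>\beta(p-2)^+$ and $q>(p-2)^+$, it follows that $f(x,a)/a^q\to0$ as $L\to\infty$, uniformly for $a$ above any fixed positive number.

\step{Step 2: The potential of the bump.}
Let $\Theta$ be a large constant, fixed below independently of $\eps,J,L$. Put
\[
r_i=\Theta^i,\qquad t_i=\Theta^{-\beta/2}r_i^{-\beta},\qquad F_i=r_i^nt_if_0(t_i).
\]
We take $L$ much larger than $r_{6J}$, so that $f(x,u)\le u^q$ in $B_{r_{6J}}$. Choose $k\in[3J,4J]$ for which $F_k$ is smallest, and let $R=r_k$. Define
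\[
g_0=(u^q+f(x,u))\one_{\Omega\cap B_R},\qquad V_0=\cP g_0,\qquad V_{i+1}=\cP\big(g_0+V_i^q\one_{B_R^c}\big).
\]
The $V_i$ increase. By \eqref{eq:mass}, \eqref{eq:ubounds}, \eqref{eq:wolff} and $q\beta>n$, induction gives $V_i\le C|x|^{-\beta}$ for $|x|\ge2$, with $C=C(n,s,p)$, provided that $R$ is large. We choose $C_1$ so that $V_i+\eps_1<\lambda$ outside $B_L$. Then $w=u$ on $\{w<V_i+\eps_1\}$, so \eqref{eq:trunc} and Lemma~\ref{lem:dom} apply inductively to each $V_i$.

The limit $V=\cP g$ satisfies $g=g_0$ in $B_R$ and $g=V^q$ outside $B_R$. The function $h:=w-V$ satisfies
\begin{equation}\label{eq:hsign}
h\ge\eps_1\ \text{ in }B^*,\qquad h\ge-\eps_1\ \text{ in }\R^n .
\end{equation}
Also $V\ge c(1+|x|)^{-\beta}$ by \eqref{eq:wolff}. We can therefore fix $\Theta$ so that, for $0\le i<6J$,
\begin{equation}\label{eq:levels}
w\ge V\ge4t_i\ \text{ in }B_{r_i},\qquad V,w\le t_i/4\ \text{ outside }B_{r_{i+1}} .
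\end{equation}
If $2\le i<6J$ and $|x|$ is comparable to $r_i$, then $g(x)\le Cr_i^{-n}$, and \eqref{eq:wh} and \eqref{eq:holder} give
\begin{equation}\label{eq:quad}
\int\min\{1,|v_{xy}|/t_i\}\,|V_{xy}|^{p-1}K\,dy\le Ct_i^{p-1}r_i^{-sp}\le Cr_i^{-n}\qquad\text{for }v=V\text{ and }v=w .
\end{equation}

\step{Step 3: A weak Harnack inequality for $h$.}
Put
\[
b_i=\inf_{B_{r_i}}h,\qquad Y_i^\pm=r_i^{sp}\int_{|y|>r_i}\frac{(h-b_i)^\pm}{|y|^{n+sp}}\,dy,\qquad Y_i=Y_i^++Y_i^- .
\]
For $1\le i<6J$ we have $0\le b_i\le t_{i-1}/4$. Since $Y_i^-\le C\sum_{l\ge i}\Theta^{-(l-i)sp}(b_i-b_{l+1})$, \eqref{eq:hsign} gives
\[
\sum_iY_i^-\le C(b_0-\inf h)\le Cb_0 .
\]
We claim that, for $3\le i\le5J$,
\begin{equation}\label{eq:claim}
S:=Y^+_{i+3}+\one_{\{i\ge k+2\}}F_i\le C\big(b_i-b_{i+3}+Y^-_{i+3}\big).
\end{equation}
Note that $S\le Ct_i$. Let $c_2$, $c_3$, $c_4$ be small constants, chosen in this order. We may assume that $Y^-_{i+3}\le c_4S$. Put $\delta=c_3S$. Choose $\zeta:[0,\infty)\to[0,1]$ with $t_i|\zeta'|+t_i^2|\zeta''|\le C$, such that
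\[
\zeta=0\text{ on }[0,t_{i+1}],\quad\zeta=1\text{ on }[2t_{i+1},t_{i-1}],\quad\zeta=c_2\text{ on }[2t_{i-1},\infty),
\]
and $\zeta\ge c_2$ on $[2t_{i+1},\infty)$. Let $\psi=V+\delta\zeta(V)+b_{i+3}$ in $B_{r_{i+3}}$, and $\psi=w$ elsewhere. Then $\psi\le w$ outside $D:=\{V>t_{i+1}\}\subset B_{r_{i+2}}$. We estimate $\cL\psi$ at $x\in D$, writing $X=V(x)^{p-2}r_i^{-sp}$.

For $|y|>r_{i+3}$, both $\psi(x)-w(y)$ and $\psi(x)-V(y)-b_{i+3}$ are comparable to $V(x)$, by \eqref{eq:levels}. Hence
\[
\cL\psi\le\cL\big(V+\delta\zeta(V)\big)+\big(CY^-_{i+3}-cY^+_{i+3}\big)X .
\]
If $|x|\ge r_{i-2}$, then \eqref{eq:chain} and \eqref{eq:quad} give $\cL(V+\delta\zeta(V))\le g+C\delta X$. If in addition $i\ge k+2$, then $|x|\ge R$, and $\cL w\ge g+f(x,u)\ge g+cF_iX$.

If $|x|<r_{i-2}$, then $\zeta(V)=c_2$ near $x$, and $V_{xy}$ is comparable to $V(x)$ wherever $\zeta(V(y))\ne c_2$. We have $\zeta(V(y))=1$ for $r_i\le|y|<r_{i+1}$, and $\zeta(V(y))<c_2$ only if $|y|\ge r_{i+1}$. Thus, for small $c_2$,
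\[
\cL\big(V+\delta\zeta(V)\big)\le g+\big(Cc_2-c(1-c_2)\big)\delta X\le g-c\delta X .
\]
Since $\cL w\ge g$, in both regions $\cL\psi\le\cL w$ on $\{w<\psi\}$ once $c_3$ and $c_4$ are small. So $\psi\le w$. This gives $b_i\ge b_{i+3}+c_2\delta$ and proves \eqref{eq:claim}. Summing over $i$,
\begin{equation}\label{eq:sum}
\sum_{i=6}^{5J}Y_i+\sum_{i=k+2}^{5J}F_i\le Cb_0 .
\end{equation}

We also have $b_0>0$. In case (L), $b_0\ge\eps_1$, independently of $\xi$. In case (G), $b_0=0$ would imply $h=0$ outside $B_{r_6}$ by \eqref{eq:sum}. But then $u=V$ near the singular point, where $V<\lambda$, and this contradicts the unboundedness of $u$.

\step{Step 4: The mean of $h$ is close to its infimum.}
Put $E=0$ in case (a). In case (b), put
\[
E=\int_{\Omega\cap B_R}\cQ_{\overline B_\xi}+\int_{|x|>R}V^{q+1}\frac\xi{|x|}\,dx .
\]
By Lemma~\ref{lem:err}, $E\to0$ as $\xi\to0$.

Let $J\le j\le2J$ and $\bar h=h-b_j$. Let $\chi$ be convex, with $\chi=0$ on $[0,t_j]$, $\chi'=1$ on $[2t_j,\infty)$ and $\chi''\le C/t_j$. Put $\omega=\chi(w)_{xy}/w_{xy}\in[0,1]$. By \eqref{eq:young},
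\[
(p-1)\,\omega\,G(V_{xy})\bar h_{xy}\le\big(G(w_{xy})-G(V_{xy})\big)\chi(w)_{xy}.
\]
Integrate against $K$ over $\Omega\times\Omega$. The function $\chi(w)$ vanishes outside $B_{r_{j+1}}$, and $\cL w=\cL V=g$ in $\Omega\cap B_R$. So by \eqref{eq:green} the right side contributes at most $CE$. On the left we use \eqref{eq:comm} with $P=\chi'(w)$, and then \eqref{eq:green}. We obtain
\begin{equation}\label{eq:dual}
\int_\Omega g\chi'(w)\bar h\le\int_\Omega|\bar h|\,m_j+CE,\qquad m_j(x):=\int|\omega-\chi'(w(x))|\,|V_{xy}|^{p-1}K\,dy .
\end{equation}
We estimate $m_j$ in three regions.
\begin{itemize}
\item If $|x|<r_{j-1}$, only points with $|y|\ge r_j$ contribute, and $1-\omega\le Ct_j/w(x)$. Hence $m_j\le Ct_jr_j^{-sp}u^{p-2}$.
\item If $r_{j-1}\le|x|\le r_{j+2}$, then $m_j\le Cr_j^{-n}$ by \eqref{eq:quad}.
\item If $|x|>r_{j+2}$, only points $y\in B_{r_{j+1}}$ contribute. As $\int_{B_{r_{j+1}}}V^{p-1}\le Cr_j^{sp}$ by \eqref{eq:wh}, we get $m_j\le Cr_j^{sp}|x|^{-n-sp}$.
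\end{itemize}
In particular, $m_j\le u^q/2$ in $B_{r_6}$ if $J$ is large, and $m_j\le C\Theta^{-(j-i)(\beta+sp)}r_i^{-n}$ for $r_i\le|x|<r_{i+1}$ and $6\le i<j$. In $B_{r_j}$ we have $\bar h\ge0$ and $\chi'(w)=1$. Therefore \eqref{eq:dual} yields
\[
\int_{\Omega\cap B_{r_j}}\bar h\,u^q\le CY_j+C\sum_{i=6}^{j-1}\Theta^{-(j-i)(\beta+sp)}(Y_i+b_i-b_j)+CE .
\]
By \eqref{eq:sum}, the sum over $j\in[J,2J]$ of the first two terms on the right is at most $Cb_0$. Fix $j$ for which they are at most $Cb_0/J$. By \eqref{eq:sum} again,
\[
\int_{B_R\setminus B_{r_j}}hu^q\le C\sum_{i=j}^{k}(Y_i+b_0)r_i^{n-q\beta}\le Cb_0/J .
\]
Let $m:=\int_{\Omega\cap B_R}u^q$, so that $c\le m\le C$. Since $u\ge\kappa$ and $\bar h\ge b_0-b_j$ in $B_1$, we have proved
\begin{equation}\label{eq:mean}
\int_{\Omega\cap B_R}hu^q\le mb_j+C\big(b_0/J+E\big),\qquad b_0-b_j\le C\big(b_0/J+E\big).
\end{equation}

\step{Step 5: Conclusion.}
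Let $t_*=t_{\lfloor J/2\rfloor}$ and
\[
\Phi(a)=a^q+(1-\eps)\,q\,b_j\,a^{q-1}\one_{\{a>t_*\}}+(1-\eps)f_0(a)\one_{\{a>t_{k-1}\}} .
\]
By \eqref{eq:levels}, $\{V>t_*\}\subset B_{r_j}$ and $\{V>t_{k-1}\}\subset B_R$. Moreover $b_j/t_*\to0$ as $J\to\infty$. We claim that
\begin{equation}\label{eq:gPhi}
g\ge\Phi(V)\ \text{ in }\Omega,\qquad Vf(x,u)\le(1+\eps)Vf_0(V)+\eps hu^q\ \text{ in }\Omega\cap B_R .
\end{equation}
Outside $B_R$ we have $g=V^q=\Phi(V)$. At points of $\Omega\cap B_R$ where $u\le(1+\delta_0)V$, the claim follows from (f1) and from $u\ge V+b_j$ in $B_{r_j}$. At the remaining points, $u^q\ge(1+\delta_0)^qV^q\ge\Phi(V)$, $V\le h/\delta_0$ and $f\le\eps\delta_0u^q$, provided that $J$ and $L$ are large.

Since $\Phi(a)\le Ca^q$, the term containing $\pi_{\Omega^c}$ in Proposition~\ref{prop:poho} is at most $CE$. That proposition, \eqref{eq:gPhi} and $V(u^q-V^q)\le q\,hu^q$ give
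\begin{equation}\label{eq:final}
(1-\eps)b_j\int_\Omega(V^q-t_*^q)^++\mathcal F\le\Big(\frac q{q+1}+\eps\Big)\int_{\Omega\cap B_R}hu^q+CE ,
\end{equation}
where
\[
\mathcal F:=(1-\eps)\int_{\Omega\cap\{V>t_{k-1}\}}\int_{t_{k-1}}^{V(x)}f_0(a)\,da\,dx-\frac{1+\eps}{q+1}\int_{\Omega\cap B_R}Vf_0(V) .
\]
We may assume that $\lambda\le\eps t_k$. By (f1), (f2) and $p<q+1$, for small $\eps$,
\[
\mathcal F\ge\Big(\frac{(1-\eps)^2}p-\frac{1+\eps}{q+1}\Big)\int_{\Omega\cap B_R}Vf_0(V)-CF_k\ge c\sum_{i=1}^{k-1}F_i-CF_k .
\]
The choice of $k$, the bound $F_{k+1}\le CF_k$ and \eqref{eq:sum} give
\[
JF_k\le\sum_{i=1}^{k-1}F_i+CF_k+Cb_0 .
\]
Hence $\mathcal F\ge-Cb_0/J$ for large $J$.

Next, \eqref{eq:mean} and $b_j\le t_{J-1}$ show that $\int_{\Omega\cap B_R}hu^q$ is small when $J$ is large and $E$ is small. We have $u^q-V^q\le Chu^{q-1}$. By \eqref{eq:ubounds}, $u$ is bounded below on each fixed ball, and outside a large fixed ball $u^q\one_{B_R}$ has small integral. Therefore $\int_\Omega(V^q-t_*^q)^+\ge(1-\eps)m$. Now \eqref{eq:final} and \eqref{eq:mean} give
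\[
\Big((1-\eps)^2-\frac q{q+1}-\eps\Big)mb_j\le C\big(b_0/J+E\big).
\]
For small $\eps$ and large $J$, this and \eqref{eq:mean} imply $b_0\le CE$. In case (a) this contradicts $b_0>0$. In case (b) it contradicts $b_0\ge\eps_1$ as $\xi\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{sec:local}

Steps 1--3 below hold in both cases (L) and (G). In case (L), all points and radii are taken so small that the balls which occur lie in $B_{R_*}$. Constants may now depend on $u$.

By \eqref{eq:mass} and Fatou's lemma, there is $C_*=C_*(n,s,p)$ with the following property. If a limit $U$ of rescalings of $u$ is radially nonincreasing about $z_0$, then $U\le C_*|y-z_0|^{-\alpha}$. Call a ball \emph{simple} if $u\le2C_*|\cdot-z|^{-\alpha}$ in it for some $z\in\R^n$. Define
\[
\rho(x):=\sup\{r\le|x|/8:\ B_r(x)\text{ is simple}\}.
\]
This function is positive and $1$-Lipschitz.

Let $\cM(\Omega;x,r,\Lambda)$ denote the part of $\cM(\Omega)$ that comes from $B_{\Lambda r}(x)$ and from levels between $\Lambda^{-1}r^{-\alpha}$ and $\Lambda r^{-\alpha}$. That is, in \eqref{eq:A} we keep only intervals in this ball and levels $t,t'$ in this range. In $\int_\Omega(u-V_\Omega)u^q$ we keep only points of this ball at which $u$ lies in this range.

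\step{Step 1: Blow-up limits.}
Consider $u_k(y)=\varrho_k^\alpha u(x_k+\varrho_ky)$. Assume either that $|x_k|/\varrho_k\to\infty$, and put $Y=\R^n$; or that $x_k=0$ and $\varrho_k\to0$ (or $\varrho_k\to\infty$ in case (G)), and put $Y=\R^n\setminus\{0\}$.

\begin{lemma}\label{lem:limit}
Suppose that $\rho(x_k+\varrho_ky)/\varrho_k$ is bounded below on each compact subset of $Y$ for large $k$. Then a subsequence of $u_k$ converges locally uniformly in $Y\setminus Z$ to a function $U$, where $Z$ is locally finite in $Y$ and $U$ is unbounded near each point of $Z$.

Suppose also that $\cM(\Omega_k;x_k,\varrho_k,\Lambda_k)\to0$, where $\Lambda_k\to\infty$ and the rescaled sets $\Omega_k$ exhaust $Y$. Then $U$ is radially nonincreasing about a point $z_0$, and $Z\subset\{z_0\}$.
\end{lemma}

\begin{proof}
Cover $Y$ by simple balls and use \eqref{eq:mass} and \eqref{eq:holder}. A subsequence converges locally uniformly outside a locally finite set $Z$. We may assume that, for each $z\in Z$, the supremum of $u_k$ over every neighbourhood of $z$ tends to infinity. Then $u_k\le2C_*|y-z_k|^{-\alpha}$ near $z$, for some $z_k\to z$.

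Suppose that $U$ is bounded near $z\in Z$. Fix a small $r>0$, and let $r_k\ge0$ be the least number such that $|y-z_k|^\alpha u_k\le\eta_0$ for $r_k<|y-z_k|\le r$. Then $r_k\to0$. By Lemma~\ref{lem:decay}, $r_k>0$ for large $k$, since otherwise $u_k\le Cr^{-\alpha}$ near $z$. So $u_k=\eta_0r_k^{-\alpha}$ at some point of $\partial B_{r_k}(z_k)$. By \eqref{eq:harnack} and \eqref{eq:mass}, $u_k\ge\kappa r_k^{-\alpha}$ in $B_{r_k}(z_k)$, with $\kappa=\kappa(n,s,p)$. This contradicts Proposition~\ref{prop:neck}(a).

For the second assertion we may assume that $U\not\equiv0$. Then $U>0$ by \eqref{eq:mass}. By \eqref{eq:wh} and \eqref{eq:holder}, a subsequence of the rescaled potentials $V_{\Omega_k}$ converges locally uniformly in $Y\setminus Z$ to some $\widetilde V\le U$. Fatou's lemma gives $\int(U-\widetilde V)U^q=0$, so $\widetilde V=U$. Lemma~\ref{lem:rigid} now shows that $\cA(U)=0$ and that $U$ is radially nonincreasing about some $z_0$. It is locally bounded away from $z_0$, so $Z\subset\{z_0\}$.
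\end{proof}

\step{Step 2: Counting minimal scales.}
Call $x$ \emph{$\Lambda$-minimal} if $\rho(x)\le|x|/\Lambda^2$ and $\rho\ge\rho(x)/4$ in $B_{\Lambda\rho(x)}(x)$. We claim that there are $\Lambda\ge8$ and $\delta>0$ such that
\begin{equation}\label{eq:cost}
\cM(\Omega;x,\rho(x),\Lambda)\ge\delta\qquad\text{whenever $x$ is $\Lambda$-minimal and }B_{\Lambda\rho(x)}(x)\subset\Omega .
\end{equation}
Otherwise Lemma~\ref{lem:limit} applies to a sequence $x_k$ with $\varrho_k=\rho(x_k)$, and the limit satisfies $U\le C_*|y-z_0|^{-\alpha}$. If $Z=\varnothing$, uniform convergence gives $u_k\le2C_*|y-z_0|^{-\alpha}$ in $B_2$ for large $k$. If $Z=\{z_0\}$, then $u_k\le2C_*|y-z_k|^{-\alpha}$ near $z_0$, and uniform convergence gives the same bound in the rest of $B_2$. In both cases $B_{2\rho(x_k)}(x_k)$ is simple, which is impossible. Fix such $\Lambda$ and $\delta$.

Choose a maximal family of points $x_i$ for which the balls $B_{\rho_i/10}(x_i)$ are disjoint, where $\rho_i=\rho(x_i)$. The balls $B_{\rho_i/4}(x_i)$ then form a cover. Let $N(B)$ be the number of $\Lambda$-minimal points $x_i$ in $B$. Each term of $\cM(\Omega)$ is counted in $\cM(\Omega;x_i,\rho_i,\Lambda)$ for boundedly many $i$, because its level determines $\rho_i$ up to a bounded factor. So \eqref{eq:cost} gives
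\begin{equation}\label{eq:count}
\#\{i:\ x_i\text{ is $\Lambda$-minimal},\ B_{\Lambda\rho_i}(x_i)\subset\Omega\}\le C\cM(\Omega).
\end{equation}

Suppose that $\rho_i\le|x_i|/\Lambda^2$ and that $x_i$ is not $\Lambda$-minimal. Then there is $x_j$ with $\rho_j<\rho_i/3$ and $|x_j-x_i|\le(\Lambda+1)\rho_i$. We may repeat this, and the process stops because $\rho$ is locally bounded below. Hence:
\begin{equation}\label{eq:desc}
\text{if }\rho_i\le\frac{|x_i|}{2\Lambda^2},\text{ there is a $\Lambda$-minimal }x_j\text{ with }|x_j-x_i|\le4\Lambda\rho_i .
\end{equation}
A given $x_j$ arises from boundedly many $i$ with $\rho_i$ in any one dyadic range.

In $B_{\rho_i/4}(x_i)$ we have $\ell(y)\ge c\min\{\rho_i,|y-z_i|\}$ for some point $z_i$. So for $\theta>0$, the integral of $\ell^{\theta-n}$ over the intersection of this ball with any ball of radius $R$ is at most $C_\theta\min\{\rho_i,R\}^\theta$. Let $R\le|x|/100$ and let $\eps$ be small. Apply \eqref{eq:desc} to the indices with $\rho_i\le\eps R$. At most $C_\eps$ of the other balls meet $B_{3R}(x)$. Therefore
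\begin{equation}\label{eq:ellsum}
\int_{B_{3R}(x)}\ell^{\theta-n}\le C_\theta(\eps R)^\theta N(B_{4R}(x))+C_{\theta,\eps}R^\theta .
\end{equation}
Apply \eqref{eq:count} and Proposition~\ref{prop:M} to $\Omega=B_{R'}(x)$, and average over $R'\in(2R,3R)$. Since $s<1$, and boundedly many $x_i\in B_R(x)$ have $\Lambda\rho_i>R$, we obtain
\[
N(B_R(x))\le C+CR^{-s}\int_{B_{3R}(x)}\ell^{s-n}\le C\eps^sN(B_{4R}(x))+C_\eps .
\]
Fix $x_*\ne0$. Let $N_*$ be the supremum of $N(B_R(x))$ over all balls with $B_{8R}(x)\subset B_{|x_*|/100}(x_*)$; it is finite. Cover such a ball by a bounded number of balls of radius $R/8$ centred in it, and apply the last estimate to each of them. This gives $N_*\le C\eps^sN_*+C_\eps$. For small $\eps$ we conclude that $N_*\le C$, independently of $x_*$. By \eqref{eq:ellsum},
\begin{equation}\label{eq:univ}
\int_{R<|x|<2R}\ell^{\theta-n}\,dx\le C_\theta R^\theta\qquad\text{for every }\theta>0 .
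\end{equation}
This holds for all small $R$ in case (L), and for all $R$ in case (G).

\step{Step 3: Limits centred at the origin are radial.}
Apply Proposition~\ref{prop:M} to $\Omega=\{\xi<|x|<R\}$, and average over $\xi\in(\xi_0,2\xi_0)$ and $R\in(R_0,2R_0)$. By \eqref{eq:univ} with $\theta=s$, the contributions of the dyadic shells form two geometric series. So for all $\xi_0<R_0/2$ there is such an annulus with
\begin{equation}\label{eq:total}
\cM(\Omega)\le C ,
\end{equation}
where $C$ is independent of $\xi_0$ and $R_0$. By \eqref{eq:count}, only finitely many $\Lambda$-minimal points $x_i$ lie near the origin. By \eqref{eq:desc}, $\rho(x)\ge c|x|$ for small $|x|$. In case (G), the same holds for large $|x|$.

Thus Lemma~\ref{lem:limit} applies to $u_k=\varrho_k^\alpha u(\varrho_k\,\cdot)$ whenever $\varrho_k\to0$, and in case (G) also whenever $\varrho_k\to\infty$. Pass to a convergent subsequence. Given an integer $m$, choose $m$ indices $k\ge m$ whose scales are so widely separated that the level ranges $(m^{-1}\varrho_k^{-\alpha},m\varrho_k^{-\alpha})$ are disjoint. Choose $\Omega$ as in \eqref{eq:total} containing the sets $\{\varrho_k/m<|x|<m\varrho_k\}$. For one of these indices, $\cM(\Omega;0,\varrho_k,m)\le C/m$. Letting $m\to\infty$ and using Lemma~\ref{lem:limit}, we conclude:
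\begin{equation}\label{eq:radial}
\text{every such limit $U$ is radially nonincreasing about some }z_0,\text{ and }Z\subset\{z_0\}.
\end{equation}

\step{Step 4: Conclusion.}
We work in case (L), and assume that $u$ is unbounded near $0$; otherwise the singularity is removable by Lemma~\ref{lem:basic}.

Suppose that the limit along some sequence $\varrho_k\to0$ is $U\equiv0$. Then $Z=\varnothing$, and $u_k\to0$ locally uniformly in $\R^n\setminus\{0\}$. For fixed $M$, the part of $\mathcal H(\varrho_k)$ that comes from $|x|<M\varrho_k$ tends to $0$, since $\ell=|x|/8$ there for large $k$. By \eqref{eq:univ} and $u\ell^\alpha\le1$, the remaining part is at most $CM^{-\nu}$. So condition (b) of Proposition~\ref{prop:neck} holds for all small balls centred at $0$.

Let $\varrho_k'\ge0$ be the least number such that $|x|^\alpha u\le\eta_0$ for $\varrho_k'<|x|\le\varrho_k$. Then $\varrho_k'/\varrho_k\to0$, and $\varrho_k'>0$ by Lemma~\ref{lem:decay}. We have $|x|^\alpha u=\eta_0$ at some point with $|x|=\varrho_k'$. Hence a limit along $\varrho'_k$ is not identically zero. By \eqref{eq:mass}, there is $\kappa>0$ such that $u\ge\kappa(\varrho_k')^{-\alpha}$ in $B_{\varrho_k'}$ along a subsequence. This contradicts Proposition~\ref{prop:neck}(b).

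So no limit vanishes identically. By compactness and \eqref{eq:mass}, $u\ge c|x|^{-\alpha}$ near $0$. Every limit then satisfies $U\ge c|y|^{-\alpha}$, which forces $z_0=0$ in \eqref{eq:radial}, and hence $Z=\varnothing$. Thus every sequence $\varrho_k\to0$ has a subsequence along which $\varrho_k^\alpha u(\varrho_k\,\cdot)$ converges uniformly on $\partial B_1$ to a constant in $[c,C_*]$. This proves \eqref{eq:rate} and \eqref{eq:sym}.\qed

\section{Proof of Theorem~\ref{thm:global}}\label{sec:global}

We are in case (G), and $u(x)\to\infty$ as $x\to0$ by Theorem~\ref{thm:local}.

We use the following result of Biswas and Sen \cite[Theorems~1.1 and~1.2]{BS}, stated for $p<\frac2{1-s}$. If $\cL v=g\in C^{\theta}(\overline B_2)$ in $B_2$, then $v\in C^{\theta'}(\overline B_1)$ for every $\theta'<\min\{1,\frac{sp+\theta}{p-1}\}$, and $v$ is Lipschitz in $\overline B_1$ if $sp+\theta>p-1$. The norms are bounded in terms of $\sup_{B_2}|v|$, $T(v;0,2)$ and $\|g\|_{C^\theta}$.

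Start from \eqref{eq:holder} and apply this result finitely many times with $g=u^q$. It follows that $u$ is locally Lipschitz in $\R^n\setminus\{0\}$. Quantitatively, suppose that $u$ is comparable to $t\le Cr^{-\alpha}$ in $B_{2r}(x)$ and that $T(u;x,r)\le Ct$. Then $|\nabla u|\le Ct/r$ in $B_r(x)$.

\step{Step 1: Choice of radii.}
Let $m(R)=\inf_{B_R}u$. By \eqref{eq:mass}, $R^{\alpha/2}m(R)\to0$ as $R\to\infty$. So there are $R_k\to\infty$ with
\[
R_k^{\alpha/2}m(R_k)\le R^{\alpha/2}m(R)\qquad\text{for }1\le R\le R_k .
\]
By \eqref{eq:radial}, after passing to a subsequence there is $\theta\in(0,1/8)$ such that the functions $R_k^\alpha u(R_k\,\cdot)$ are uniformly bounded on each compact subset of $B_{4\theta}\setminus\{0\}$. Put $R=\theta R_k$ and $t=\sup_{R/2\le|x|\le2R}u$. By \eqref{eq:harnack} and \eqref{eq:mass}, $m(R_k)\le t\le Cm(R_k)$. The choice of $R_k$ then gives $\vartheta\in(0,1/2)$, independent of $k$, such that $u\ge8t$ in $B_{\vartheta R}$. Moreover,
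\begin{equation}\label{eq:annulus}
T(u;0,R)\le Ct\le CR^{-\alpha},\qquad ct\le u\le Ct\ \text{ and }\ |\nabla u|\le Ct/R\ \text{ for }\vartheta R/8\le|x|\le2R .
\end{equation}
Constants below do not depend on $k$.

\step{Step 2: A compactly supported truncation.}
Let $\chi$ be convex, with $\chi=0$ on $[0,t]$, $\chi'=1$ on $[2t,\infty)$ and $\operatorname{Lip}((\chi')^{p-1})\le C/t$. Put $v=\chi(u)\one_{B_R}$. Then $v$ is supported in $\overline B_{R/2}$. In $B_{\vartheta R}$ we have $v=u-t'$ for a constant $t'\in[t,2t]$. By \eqref{eq:chain} and \eqref{eq:annulus},
\[
|\cL v|\le Ct^{p-1}R^{-sp}\qquad\text{for }\vartheta R/4\le|x|\le3R/4 .
\]
In $B_{\vartheta R/2}\setminus\{0\}$ we have $\cL v=u^q+f(x,u)$, where
\[
f(x,a)=\int_{|y|>\vartheta R}\big[G(a-t'-v(y))-G(a-u(y))\big]K\,dy .
\]
For $a\ge t$ this satisfies $|f|+R|\nabla_xf|\le CR^{-sp}(t^{p-1}+ta^{p-2})$. Let $\zeta$ be a cutoff function equal to $1$ in $B_{\vartheta R/4}$ and supported in $B_{\vartheta R/3}$, with $|\nabla\zeta|\le C/R$. Set
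\[
\Psi(x,b)=\zeta(x)\big[(b+t')^q+f(x,b+t')\big].
\]
Then
\begin{equation}\label{eq:Lv}
|\cL v-\Psi(x,v)|\le Ct^{p-1}R^{-sp}\one_{\{|x|\ge\vartheta R/4\}}\qquad\text{in }B_{3R/4}\setminus\{0\}.
\end{equation}
By \eqref{eq:univ} with exponent $n-\alpha$, we have $\int_{B_R}u\le\int_{B_R}\ell^{-\alpha}\le CR^{n-\alpha}$. Together with \eqref{eq:annulus}, this gives
\begin{equation}\label{eq:force}
\int\int_0^{v(x)}|\nabla_x\Psi(x,b)|\,db\,dx\le CR^{-1-sp}\int_{B_R}\big(t^{p-1}u+tu^{p-1}\big)\le\frac CR .
\end{equation}

\step{Step 3: Energy comparison.}
Fix $e\in\mathbb S^{n-1}$ and $\lambda>0$, and take $\sigma(c)=\min\{(c-\lambda)^+,1\}$. Let $v_M=\min\{v,M\}$. For large $M$, this function is continuous, compactly supported and of finite energy. Put $\varphi_\tau=S_\tau v_M-v_M$.

All sufficiently high superlevel sets of $v$ lie in $B_\lambda$, so they do not move. Hence, for large $M$, the function $\varphi_\tau$ is independent of $M$ and vanishes in a fixed neighbourhood of $0$. All speeds are at most $1$, so
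\[
|\varphi_\tau(x)|\le\sup_{|b|\le\tau}|v_M(x+be)-v_M(x)| .
\]
Thus $\|\varphi_\tau\|_\infty=O(\tau)$ for fixed $k$, and $|\varphi_\tau|\le C\tau t/R$ for $|x|\ge\vartheta R/4$.

Since $\Psi$ is continuous, the layer cake formula gives
\[
\int\Psi(x,v)\varphi_\tau=\int_0^M\Big(\int_{\{S_\tau v_M>b\}}-\int_{\{v_M>b\}}\Big)\Psi(x,b)\,dx\,db+o(\tau).
\]
The flow preserves measure and moves points by at most $\tau$. By \eqref{eq:force}, the right side is therefore at most $C\tau/R+o(\tau)$ in absolute value. The error in \eqref{eq:Lv} contributes at most $C\tau t^pR^{n-sp-1}\le C\tau/R$ to $\langle\cL v,\varphi_\tau\rangle$. Finally, $\cL v_M\to\cL v$ uniformly on the support of $\varphi_\tau$ as $M\to\infty$, because $v^{p-1}$ is integrable.

By convexity, $\cE(v_M)-\cE(S_\tau v_M)\le-\langle\cL v_M,\varphi_\tau\rangle$. Divide by $\tau$ and apply Lemma~\ref{lem:flow}. Then let $M\to\infty$ and use Lemma~\ref{lem:rigid}(i). We obtain
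\[
\cA_e^\sigma(v)\le C/R .
\]

\step{Step 4: Conclusion.}
As $k\to\infty$, $v\to u$ locally uniformly in $\R^n\setminus\{0\}$. So $\cA^\sigma_e(u)=0$ by Lemma~\ref{lem:rigid}(i). Since $u\to\infty$ at the origin, a set of slices of positive measure has a component $J\subset B_\lambda$, and for such a component $\sigma(c_J)=0$. Hence in almost every slice, every bounded component $I$ has $\sigma(c_I)=0$, that is, $c_I\le\lambda$.

Let $\lambda\downarrow0$, and repeat the argument with $-e$ in place of $e$. By Lemma~\ref{lem:rigid}(ii), for a.e.\ $e$, almost every nonempty slice is an interval with midpoint $0$. By continuity, $u$ is even in $x\cdot e$ and nonincreasing in $|x\cdot e|$ along every line parallel to $e$, for every $e$. Therefore $u$ is radially symmetric and radially nonincreasing.\qed

\begin{thebibliography}{99}\small

\bibitem{BRS} A.~Biswas, S.~Roy, and A.~Sen, \emph{Strong comparison principle and symmetry results for the fractional $p$-Laplacian}, arXiv:2606.08559.

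\bibitem{BS} A.~Biswas and A.~Sen, \emph{Improved H\"older regularity of fractional $(p,q)$-Poisson equation with regular data}, arXiv:2507.09920.

\bibitem{BLS} L.~Brasco, E.~Lindgren, and A.~Schikorra, \emph{Higher H\"older regularity for the fractional $p$-Laplacian in the superquadratic case}, Adv. Math. \textbf{338} (2018), 782--846.

\bibitem{BMS} L.~Brasco, S.~Mosconi, and M.~Squassina, \emph{Optimal decay of extremals for the fractional Sobolev inequality}, Calc. Var. Partial Differential Equations \textbf{55} (2016), Paper No.~23.

\bibitem{Br} F.~Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. \textbf{110} (2000), 157--204.

\bibitem{CGS} L.~Caffarelli, B.~Gidas, and J.~Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. \textbf{42} (1989), 271--297.

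\bibitem{CJSX} L.~Caffarelli, T.~Jin, Y.~Sire, and J.~Xiong, \emph{Local analysis of solutions of fractional semi-linear elliptic equations with isolated singularities}, Arch. Ration. Mech. Anal. \textbf{213} (2014), 245--268.

\bibitem{CHVY} J.~A. Carrillo, S.~Hittmeir, B.~Volzone, and Y.~Yao, \emph{Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math. \textbf{218} (2019), 889--977.

\bibitem{CL} W.~Chen and C.~Li, \emph{Maximum principles for the fractional $p$-Laplacian and symmetry of solutions}, Adv. Math. \textbf{335} (2018), 735--758.

\bibitem{DV} M.~G. Delgadino and M.~Vaughan, \emph{Continuous symmetrizations and uniqueness of solutions to nonlocal equations}, arXiv:2310.13221.

\bibitem{DKP} A.~Di Castro, T.~Kuusi, and G.~Palatucci, \emph{Nonlocal Harnack inequalities}, J. Funct. Anal. \textbf{267} (2014), 1807--1836.

\bibitem{FS} R.~L. Frank and R.~Seiringer, \emph{Non-linear ground state representations and sharp Hardy inequalities}, J. Funct. Anal. \textbf{255} (2008), 3407--3430.

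\bibitem{GL} P.~Garain and E.~Lindgren, \emph{Higher H\"older regularity for the fractional $p$-Laplace equation in the subquadratic case}, Math. Ann. \textbf{390} (2024), 5753--5792.

\bibitem{KLL} M.~Kim, K.-A. Lee, and S.-C. Lee, \emph{The Wiener criterion for nonlocal Dirichlet problems}, Comm. Math. Phys. \textbf{400} (2023), 1961--2003.

\bibitem{KLL2} M.~Kim, K.-A. Lee, and S.-C. Lee, \emph{Wolff potential estimates and Wiener criterion for nonlocal equations with Orlicz growth}, J. Funct. Anal. \textbf{288} (2025).

\bibitem{KL} M.~Kim and S.-C. Lee, \emph{Singularities of solutions of nonlocal nonlinear equations}, arXiv:2410.13292.

\bibitem{KMPS} N.~Korevaar, R.~Mazzeo, F.~Pacard, and R.~Schoen, \emph{Refined asymptotics for constant scalar curvature metrics with isolated singularities}, Invent. Math. \textbf{135} (1999), 233--272.

\bibitem{KMS} T.~Kuusi, G.~Mingione, and Y.~Sire, \emph{Nonlocal equations with measure data}, Comm. Math. Phys. \textbf{337} (2015), 1317--1368.

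\bibitem{Li} Y.~Y. Li, \emph{Prescribing scalar curvature on $S^n$ and related problems, Part I}, J. Differential Equations \textbf{120} (1995), 319--410.

\bibitem{MW} L.~Mei and J.~Wei, \emph{A proof of the fractional Lane--Emden conjecture}, arXiv:2610.10188.

\bibitem{OAI} OpenAI, \emph{The subcritical H\'enon--Lane--Emden conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PQS} P.~Pol\'a\v cik, P.~Quittner, and Ph.~Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. \textbf{139} (2007), 555--579.

\bibitem{QZ} G.~Qin and Y.~R.-Y. Zhang, \emph{A Pohozaev-type neck proof of a conditional Harnack inequality in the critical $p$-Laplacian setting}, arXiv:2606.05990.

\bibitem{XY} M.~Xu and H.~Yang, \emph{The direct moving plane method for weak solutions of the fractional $p$-Laplacian}, arXiv:2609.02225.

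\bibitem{XY2} M.~Xu and H.~Yang, \emph{Isolated singularities of weak solutions to the Serrin-critical $p$-Laplace equation}, arXiv:2610.23045.

\bibitem{XY3} M.~Xu and H.~Yang, \emph{Isolated singularities of weak solutions to the quasilinear Lane--Emden equation}, arXiv:2611.30803.

\bibitem{Ya} H.~Yang, \emph{Asymptotic behavior of solutions to the critical $p$-Laplace equation near isolated singularities}, arXiv:2611.09440.

\bibitem{YZ} H.~Yang and W.~Zou, \emph{On isolated singularities of fractional semi-linear elliptic equations}, arXiv:1804.00817.

\bibitem{YeZ} D.~Ye and W.~Zhang, \emph{Comparison principles and symmetry for subquadratic fractional $p$-Laplacian equations}, arXiv:2609.02626.

\bibitem{Zh} Y.~R.-Y. Zhang, \emph{Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality}, arXiv:2608.09113.

\end{thebibliography}
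\end{document}
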